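\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Rc}{\mathrm{Rc}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\na}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\epsilon}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\title{On positively curved steady Ricci solitons without a tip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\ge4$, we construct complete steady gradient Ricci solitons on $\R^n$ with positive curvature operator whose potential function has no critical point. Their scalar curvature does not attain its supremum. By a theorem of Lai, the dimension restriction is optimal.
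\end{abstract}

\tableofcontents

\section{Introduction}

A steady soliton $(M^n,g,f)$ consists of a complete Riemannian manifold and a smooth function with
\begin{align}\label{E101}
\Rc=\Hess f.
\end{align}
The quantity $R+|\na f|^2$ is constant. When it is positive, we scale the metric so that
\begin{align}\label{E102}
R+|\na f|^2=1.
\end{align}
Suppose that $\Rc>0$. Since $\na R=-2\Rc(\na f)$, the functions $f$ and $R$ have the same critical points. There is at most one, called the \emph{tip}, and $R$ attains its maximum there.

The existence of a tip is a common hypothesis in the study of steady solitons. It makes $f$ comparable to the distance function, so that the manifold is exhausted by compact convex sublevel sets. It also holds for the solitons given by Hamilton's theorem on eternal solutions \cite{Ham93b}, where the maximum of $R$ is assumed to be attained. This leads to the following question.

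\begin{ques}\label{Q}
Does every steady soliton with positive sectional curvature have a tip?
\end{ques}

We review what is known in three settings.

(I) \textit{Dimensions two and three.} In dimension two the only example is Hamilton's cigar. In dimension three, Brendle \cite{Bre13} proved that the Bryant soliton is the only noncollapsed example, and Lai \cite{Lai24} found collapsed ones, the flying wings. Lai \cite{Lai25} then answered Question~\ref{Q} affirmatively in this dimension.

(II) \textit{The K\"ahler case.} Deng and Zhu \cite{DZ18} proved that a steady K\"ahler Ricci soliton with positive bisectional curvature has a tip, in every dimension.

(III) \textit{Dimensions $n\ge4$.} Many positively curved examples have been found; see \cite{Lai24}, \cite{CLL25}, and \cite{CCL24} for the K\"ahler case. These are limits of expanding solitons based at the critical point of the potential, so they have a tip by construction.

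We show that the answer to Question~\ref{Q} is negative in every dimension $n\ge4$, even under the stronger assumption of positive curvature operator.

\begin{thm}[\textbf{Main result}]\label{T101}
For every $n\ge4$ and $c\in[0,1)$, there is a steady soliton $(\R^n,g,f)$ with positive curvature operator, normalized by \eqref{E102}, such that $\na f$ vanishes nowhere and
\[
\inf|\na f|=c.
\]
In particular, $R$ has no critical point, and its supremum $1-c^2$ is not attained.
\end{thm}

The examples are collapsed at large scales, and we make no claim about $\kappa$-noncollapsed solitons. They come from the next theorem, which prescribes the growth of the potential. Throughout the paper $m=n-1\ge3$, points of $\R^m=\R^{m-1}\times\R$ are written as $x=(x',z)$, and $q=(0,1)$.

\begin{thm}[\textbf{Growth of the potential}]\label{T102}
There are arbitrarily small $\alpha>0$ with the following property. Let $p_1,\dots,p_m$ be affinely independent unit vectors in $\R^{m-1}$, and set
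\[
\nu_i=(p_i\cos\alpha,\sin\alpha),\qquad Q=\{w\in\R^m\mid\la\nu_i,w\ra\ge0\text{ for all }i\}.
\]
Then there is a normalized steady soliton $(\R^n,g,f)$ with positive curvature operator such that, for any base point $o$,
\begin{align}\label{E103}
\liminf_{y\to\infty}\frac{f(y)}{\dist(o,y)}=\min_{e\in Q,\ |e|=1}\la q,e\ra .
\end{align}
\end{thm}

The right side of \eqref{E103} is negative if the $p_i$ lie in an open hemisphere. Such a choice is possible exactly when $m\ge3$, which explains the role of the dimension.

\begin{proof}[Outline of proof of Theorem~\ref{T102}]
We thicken a polyhedral cone $P\subset\R^m$ by a circle of radius $\ep z$, and close up the circle near $\partial P$. An expanding soliton flows out of the resulting cone. Away from the axis of rotation this flow is almost static, while the axis advances into $P$ at the speed of a cigar. As $\ep\to0$, the rescaled time at which the axis reaches a point converges to the distance from $\partial P$ in an explicit conformal metric.

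We choose $P$ so that the fronts from exactly $m$ faces meet at $q$, with normals $\nu_i$. We then blow up near $q$, which need not be near the critical point of the expander. The limit is a steady soliton. The main difficulty is to prevent it from splitting off a line. For this we show that the normals of the front at the small scale must be among the $\nu_i$, and we choose the base point so that all of them occur.
\end{proof}

The use of Deruelle's expanders to produce steady solitons is due to Lai \cite{Lai24}. The combination of quadratic curvature decay with distance distortion in Section~3 follows her work on three-dimensional solitons \cite{Lai24,Lai25}. The description of a collapsed solution by a polyhedron with uniformly moving faces appears, for mean curvature flow, in the work of Bourni, Langford and Tinaglia \cite{BLT22}.

Section~2 collects the known results that we use. Section~3 constructs the expanders and estimates them away from the axis. Section~4 determines the motion of the axis. Theorems~\ref{T102} and~\ref{T101} are proved in Section~5.

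\section{Preliminaries}

We state Deruelle's existence theorem in terms of the associated Ricci flow. The symmetry assertion comes from the uniqueness part of his theorem, as in \cite{Lai24}.

\begin{thm}[\cite{Der16}, see also \cite{SS13}]\label{T201}
Let $(M,g_0)$ be the cone over a smooth, closed, simply connected manifold with $\Rm\ge1$. There is an expanding gradient soliton with $\Rm\ge0$ asymptotic to it. Thus $M$, with a suitable smooth structure at the vertex, carries a complete Ricci flow $g(t)$, $t>0$, with the following properties.

Each $g(t)$ has bounded nonnegative curvature operator and is invariant under the isometries of the link. As $t\to0$, $g(t)\to g_0$ locally smoothly away from the vertex. The dilations $\delta_\lambda$ of the cone and their generator $E$ satisfy
\begin{align}\label{E201}
\delta_\lambda^*g(\lambda^2t)=\lambda^2g(t),\qquad \frac{E}{2t}=\na f_t,\qquad \Hess f_t=\Rc+\frac{g(t)}{2t}
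\end{align}
for suitable functions $f_t$.
\end{thm}

The next two estimates are local and do not require completeness.

\begin{thm}[{\cite[Section 11.6]{Per02}, \cite[Corollary 45.1]{KL08}}]\label{T202}
Let $g(t)$, $t\in[t_0,t_1]$, be a Ricci flow with $\Rm\ge0$. Suppose that every $B_t(x,r)$ is relatively compact and has volume at least $vr^n$. Then
\[
R\le C(n,v)\big(r^{-2}+(t-t_0)^{-1}\big)\quad\text{on }B_t(x,r/4).
\]
\end{thm}

\begin{thm}[{\cite[Theorem 3.1]{Chen09}}]\label{T203}
Let $g(t)$, $t\in[0,t_1]$, be a Ricci flow for which every $B_t(x,r)$ is relatively compact. If $|\Rm|\le r^{-2}$ on $B_0(x,r)$ at time $0$, and $|\Rm|\le K/t$ on $B_t(x,r)$ for $t>0$, then $|\Rm|(x,t)\le C(n,K)r^{-2}$.
\end{thm}

We also need four standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item For the flows in Theorem~\ref{T201}, $tR(x,t)$ is nondecreasing in $t$ \cite{Ham93a}.
\item If $\Rc\le Kg$ along a minimizing geodesic $\gamma$, with $K>0$, then $\int_\gamma\Rc(\gamma',\gamma')\le C(n)\sqrt K$ \cite[Section 17]{Ham95}.
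\item A complete, noncompact, nonflat ancient Ricci flow on a surface, with bounded curvature, is a cigar \cite{Ham95,Chu07,DS06}. The cigar of asymptotic radius one is $ds^2+\tanh^2s\,d\theta^2$, with Gauss curvature $2\cosh^{-2}s$.
\item A complete ancient Ricci flow with bounded nonnegative curvature operator and Euclidean volume growth is flat \cite[Section 11.4]{Per02}.
\end{enumerate}

Our manifolds have $\Rm\ge0$ and an isometric $O(2)$-action modeled on the action on the second factor of $\R^{n-2}\times\R^2$. The fixed set $A$ of $O(2)$ is called the \emph{axis}. The fixed set $\Sigma$ of a reflection is a complete totally geodesic hypersurface. It is the double of the orbit space $B=M/O(2)$ along the totally geodesic boundary $\partial B=A$. Off the axis,
\[
g=g_B+\ell^2d\theta^2,\qquad \theta\in\R/2\pi\mathbb Z .
\]
We regard $B$ as a convex subset of $\Sigma$ and write $d=\dist(\cdot,A)$.

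The function $d$ is concave on $B$ by \cite{CG72}. So is $\ell$, since $-\Hess\ell/\ell$ gives the curvatures of the planes containing $\partial_\theta$. Geodesics of length $d(x)$ from $x$ stay in $B$, where $\ell\ge0$. Hence concavity gives
\begin{align}\label{E202}
|\na\ell|\le\ell/d .
\end{align}
This structure passes to smooth equivariant limits based at a bounded distance from the axis.

Along a flow we write $d_t$ for $d$. The function $t\mapsto d_t(x)$ is nonincreasing and locally Lipschitz for $t>0$. At almost every $t$,
\begin{align}\label{E203}
\partial_td_t(x)=-\int_\gamma\Rc(\gamma',\gamma'),
\end{align}
where $\gamma$ is any shortest geodesic from $A$ to $x$.

\section{Expanders over a polyhedral cone}

Fix a closed polyhedral cone $P=\{L_1\ge0,\dots,L_N\ge0\}\subset\R^m$ with nonempty interior, such that $z>0$ on $P\setminus\{0\}$. Here the $L_j$ are linear functions with unit gradient. All constants may depend on $P$, but not on the small parameter $\ep>0$.

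Choose a nondecreasing concave function $\chi:[0,\infty)\to[0,1]$, smooth on $(0,\infty)$, with $\chi(s)=\sqrt s$ near $0$ and $\chi(s)=1$ for $s\ge2$. Define
\[
\rho=\ep z,\qquad h=-\rho\log\sum_{j=1}^Ne^{-L_j/\rho},\qquad \ell_0=\rho\,\chi(h/\rho)\quad\text{on }\{h\ge0\}.
\]
If $u$ is concave, then so is $(\xi,\rho)\mapsto\rho\, u(\xi/\rho)$. Therefore $h$ and $\ell_0$ are concave and homogeneous of degree one. Moreover,
\begin{align}\label{E301}
\min_jL_j-\rho\log N\le h\le\min_jL_j .
\end{align}
Consider
\[
M=\Big\{\big(x',\sqrt{1-\ep^2}\,z,y\big)\in\R^m\times\R^2\ \Big|\ h(x)\ge0,\ |y|=\ell_0(x)\Big\}\cup\{0\},
\]
with its induced metric $g_0$. It is the boundary of a pointed convex cone. It is smooth away from the origin, because near $\{y=0\}$ its equation is $|y|^2=\rho h$, and $dh\ne0$ on $\{h=0\}$ by concavity. Its link is thus a sphere with $\Rm\ge1$, by the Gauss equation. Let $g(t)$ be the flow given by Theorem~\ref{T201}. Since $\Rc\ge0$, we have $g(t)\le g_0$.

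We use $x$ as a time-independent coordinate on $B$. On the region $F=\{h>2\rho\}$ the initial metric is flat:
\[
g_0=|dx|^2+\ep^2z^2d\theta^2 .
\]
Move from $x$ straight toward the nearest face of $P$ until $h=0$. Along this segment $\ell_0$ is concave, so its total variation is at most $C\rho(x)$. Together with \eqref{E301}, this gives
\begin{align}\label{E302}
d_0(x)\le\dist_{\R^m}(x,\partial P)+C\rho(x),\qquad d_0\le C\rho\ \text{ outside }F .
\end{align}
The region $F$ contains a fixed open cone. So the asymptotic volume ratio of $(\Sigma,g(t))$ is bounded below, and the Bishop--Gromov inequality gives
\begin{align}\label{E303}
|B_t^\Sigma(x,r)|\ge C^{-1}r^m\qquad\text{for all }x,r,t .
\end{align}

\begin{prop}\label{P301}
There are constants $\Lambda_0\ge4$ and $C$ such that the following statements hold for small $\ep$, where $\rho=\rho(x)$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
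\item While $d_t(x)\ge2\rho$, we have $\partial_td_t(x)\le-1/(4\rho)$.
\item If $d_t(x)\ge\Lambda_0\rho/2$, then $x\in F$, and at $(x,t)$ we have
\[
R\le\frac C{d_t^2},\qquad \max\Big\{\frac14,\,1-\frac{C\rho}{d_t}\Big\}\,g_0\le g(t)\le g_0 .
\]
\item If $d_t(x)\ge\Lambda_0\rho$, then $|B_t(x,\rho)|\ge C^{-1}\rho^n$. For every $L\ge1$, we have $R\le C_L(\rho^{-2}+t^{-1})$ on $B_t(x,L\rho)$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $r=d_t(x)$.

(i) Along a shortest geodesic $\gamma:[0,r]\to B$ from $A$ to $x$, the function $\ell$ is concave, with $\ell'(0)=1$ and $\ell(r)\le\rho$. By \eqref{E202}, $|\ell'(r)|\le\rho/r\le1/2$. The tangent line at $r$ shows that $\ell\le2\rho$ on $\gamma$. Hence
\[
\int_\gamma\Rc(\gamma',\gamma')\ge\int_0^r\frac{-\ell''}{\ell}\ge\frac{1-\ell'(r)}{2\rho}\ge\frac1{4\rho}.
\]

(ii) On $B_0(x,r/8)$ we have $d_0\ge7r/8$, while the function $\rho$ is at most $(2/\Lambda_0+\ep)r$. By \eqref{E302}, this ball lies over $F$ if $\Lambda_0$ is large and $\ep$ is small. In particular, it is flat.

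Lift the flow to the cover $\Int B\times\R$ of $M\setminus A$. For $0\le t'\le t$ we have $d_{t'}(x)\ge r$, so the ball $B_{t'}(\tilde x,r/2)$ in the cover is relatively compact. By \eqref{E202}, $\ell$ lies between $\ell(x)/2$ and $2\ell(x)$ on $B_{t'}^\Sigma(x,r/4)$. Thus the lifted ball contains
\[
B_{t'}^\Sigma(x,r/4)\times\{|\theta|<r/(8\ell(x))\},
\]
and by \eqref{E303} its volume is at least $C^{-1}r^n$. Theorem~\ref{T202} gives $R\le C(r^{-2}+1/t')$ on $B_{t'}(\tilde x,r/8)$. This proves $R(x,t)\le Cr^{-2}$ when $t\ge r^2$. When $t\le r^2$, the same bound follows from Theorem~\ref{T203}.

The bound $R\le Cd_{t'}^{-2}$ holds at $x$ at all earlier times as well. By (i),
\[
\int_0^tR(x,t')\,dt'\le4C\rho\int_r^\infty\frac{ds}{s^2}=\frac{4C\rho}r .
\]
The metric comparison now follows from $0\le\Rc\le Rg$, after increasing $\Lambda_0$.

(iii) For $t'\le t$, part (ii) applies at every point of $B_0(x,\rho)$, and this ball is contained in $B_{t'}(x,\rho)$. So $|B_{t'}(x,\rho)|\ge C^{-1}\rho^n$. Apply Theorem~\ref{T202} on $M$ with radius $4L\rho$, and let $t_0\to0$.
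\end{proof}

We record two consequences. First, a curve in $B$ of $g(t)$-length $s$ that lies in $\{d_t\ge\Lambda_0\rho/2\}$ has Euclidean length at most $2s$. Along it,
\begin{align}\label{E304}
\rho\ \text{ changes by at most }\ 2\ep s .
\end{align}
Given a lower bound for $d_t$ along a curve, this lets us check by continuity that the curve stays in that region.

Second, consider a sequence $(\ep_j,x_j,t_j)$ with $\Lambda_0\le d_{t_j}(x_j)/\rho(x_j)\le C$ and $t_j/\rho(x_j)^2\to\infty$. Rescale the flows so that $\rho(x_j)=1$ and base them at $(x_j,t_j)$. By (iii), (F1) and Hamilton's compactness theorem, a subsequence converges smoothly and equivariantly to a complete ancient Ricci flow.

\section{The motion of the axis}

We first compute the speed of the axis, as seen from a distance that is large compared with $\rho$ but small compared with $z$.

\begin{prop}\label{P401}
Let $\gamma$ be a shortest $g(t)$-geodesic from $A$ to $x=(x',z)$, and let $\rho=\rho(x)$.
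\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $4\Lambda_0\rho\le d_t(x)\le z/4$, then $\int_\gamma\Rc(\gamma',\gamma')\le C(\rho^{-1}+t^{-1/2})$.
\item For every $\eta\in(0,1)$ there is $\Lambda=\Lambda(\eta)\ge4\Lambda_0$ such that, if $\Lambda\rho\le d_t(x)\le z/\Lambda$ and $t\ge\Lambda\rho^2$, then
\[
\Big|\rho\int_\gamma\Rc(\gamma',\gamma')-2\Big|\le\eta .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Parametrize $\gamma$ so that $d_t(\gamma(s))=s$, and put $y=\gamma(2\Lambda_0\rho)$. Following $\gamma$ from $x$ to $y$ and using \eqref{E304}, we obtain
\begin{align}\label{E401}
\Big|\frac{\rho(\gamma(s))}{\rho}-1\Big|\le\frac{2d_t(x)}z\le\frac12\qquad\text{for }s\ge2\Lambda_0\rho .
\end{align}
So Proposition~\ref{P301}(ii) applies on this part of $\gamma$, and (iii) applies at $y$. Therefore $R\le C(\rho^{-2}+t^{-1})$ along all of $\gamma$, and (i) follows from (F2).

Suppose that (ii) fails for some $\eta$ along a sequence with $\Lambda_j\to\infty$. Rescale so that $\rho(x_j)=1$, and take a limit $(M_\infty,g_\infty(t))_{t\le0}$ based at $(y_j,t_j)$. At time $0$, the geodesics converge to a ray $\gamma$ with $d(\gamma(s))=s$. Any path in $\Sigma_\infty$ from $\gamma(s)$ to its mirror image crosses the axis. Hence $\gamma$ and its mirror image form a line, and $\Sigma_\infty$ splits along it.

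By Proposition~\ref{P301}(ii) and \eqref{E401}, as $s\to\infty$ we have
\[
\frac{|B^{\Sigma_\infty}(\gamma(s),s/2)|}{\omega_m(s/2)^m}\to1,\qquad \ell(\gamma(s))\to1,\qquad R(\gamma(s))\le Cs^{-2}.
\]
Translating along the line, we see that $\Sigma_\infty$ has asymptotic volume ratio one. So $\Sigma_\infty=\R^m$, and $B_\infty$ is a flat half-space. The nonnegative concave function $\ell$ is constant on lines parallel to the boundary. Thus $(M_\infty,g_\infty(0))$ is the product of $\R^{n-2}$ with a rotationally symmetric plane of bounded curvature and asymptotic radius one.

By (F1), the curvature is bounded at earlier times too. The strong maximum principle \cite{Ham86} then shows that the whole flow splits. By (F3), the surface factor is the cigar of radius one. Consequently, for every large $s$,
\[
\int_0^s\Rc(\gamma_j',\gamma_j')\longrightarrow2\tanh s .
\]
The integral over the rest of $\gamma_j$ is at most $C/s$, by Proposition~\ref{P301}(ii). So the full integral tends to $2$, a contradiction.
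\end{proof}

In the time variable $\tau=t/\ep$, the axis therefore moves at speed $2/z$. Let
\[
\hat g=\frac{z^2}4|dx|^2,\qquad T(x)=\dist_{\hat g}(x,\partial P).
\]
The next result says that $T$ is the limiting arrival time of the axis.

\begin{prop}\label{P402}
Fix $\tau_0>0$ and $x\in\Int P$, and let $\ep\to0$ along any sequence.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $T(x)>\tau_0$, then $\liminf d_{\ep\tau_0}(x)>0$.
\item If $x_\ep\to x$ and $d_{\ep\tau_0}(x_\ep)\ge2\rho(x_\ep)$, then $T(x)\ge\tau_0$.
\end{enumerate}
\end{prop}

\begin{proof}
The functions $d_{\ep\tau}(x)$ are nonincreasing in $\tau$. On any compact convex subset of $\Int P$, they are $1$-Lipschitz in $x$ for small $\ep$. By Helly's theorem, any subsequence has a further subsequence along which they converge, for every $\tau\ge0$ and locally uniformly in $x$, to a function $D(x,\tau)$. Set
\[
S(x)=\sup\{\tau\mid D(x,\tau)>0\}.
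\]
We claim that $S=T$.

By \eqref{E302} and Proposition~\ref{P301}(i), $S(x)\le4z\dist_{\R^m}(x,\partial P)$. So $S$ is finite and tends to zero at $\partial P$.

Fix $\eta$ and let $\Lambda=\Lambda(\eta)$. By Proposition~\ref{P401}(i), the quantity $\min\{d_t(x),z/\Lambda\}$ changes by $O(\ep)$ during $0\le t\le\Lambda\rho^2$. After that time, Proposition~\ref{P401}(ii) applies. It follows that $\min\{D,z/\Lambda\}$ is continuous in $\tau$, that $S>0$ in $\Int P$, and that
\begin{align}\label{E402}
\frac{2-\eta}z\big(S(x)-\tau\big)\le D(x,\tau)\le\frac{2+\eta}z\big(S(x)-\tau\big)\quad\text{whenever }0<D(x,\tau)<\frac z\Lambda .
\end{align}

Let $x,y$ be close, with $S(y)<S(x)$, and take $\tau=S(y)$. Then $D(y,\tau)=0$, so $D(x,\tau)\le|x-y|$. By \eqref{E402}, $S(x)-S(y)\le z|x-y|/(2-\eta)$. Since $\eta$ is arbitrary, $S$ is $1$-Lipschitz for $\hat g$. Hence $S\le T$.

Next take $\tau$ slightly less than $S(x)$, so that $r=D(x,\tau)$ is small and positive. Follow a shortest $g(\ep\tau)$-geodesic from $x$ toward the axis until $d_{\ep\tau}$ drops to a given $r'\in(0,r)$. By Proposition~\ref{P301}(ii), this arc has Euclidean length at most $r+o(1)$. Letting $\ep\to0$ and then $r'\to0$, we find $y$ with $|y-x|\le r$ and $D(y,\tau)=0$. By \eqref{E402},
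\[
S(x)-S(y)\ge S(x)-\tau\ge\frac{z|x-y|}{2+\eta}.
\]
Such points $y\ne x$ exist arbitrarily close to every interior point $x$, for every $\eta$. So for $\lambda\in(0,1)$ and $x_0\in\Int P$, the proper function $S+\lambda\dist_{\hat g}(x_0,\cdot)$ on $P$ has no interior minimum. Its minimum lies on $\partial P$, which gives $S(x_0)\ge\lambda T(x_0)$. This proves the claim.

Part (i) follows at once. In (ii), Proposition~\ref{P301}(i) gives $D(x,\tau)\ge(\tau_0-\tau)/(4z)$ for $\tau<\tau_0$. Hence $T(x)=S(x)\ge\tau_0$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{T102}]
For small $a>0$, take
\[
P=\{(x',z)\mid |x'_k|\le z\text{ for all }k,\quad\la p_i,x'\ra\ge-az\text{ for all }i\}.
\]
Let $T_i$ be the $\hat g$-distance to the hyperplane $\{\la p_i,x'\ra=-az\}$. These hyperplanes pass within distance $O(a)$ of $q$, while the other faces stay away from $q$. So if $a\le a_0(n)$, each $T_i$ is smooth near $q$, and $T=\min_iT_i$ there.

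The metric $\hat g$ is invariant under orthogonal transformations of $x'$. Hence $T_i(q)=\tau_0$ depends only on $a$, and $\na T_i(q)$ is a combination of $(p_i,0)$ and $q$ with coefficients depending only on $a$. Its Euclidean length is $1/2$, and its $p_i$-component is positive. Since $T_i$ is homogeneous of degree two, $\la\na T_i(q),q\ra=2\tau_0$. Therefore
\[
2\na T_i(q)=\nu_i=(p_i\cos\alpha,\sin\alpha),\qquad\sin\alpha=4\tau_0 .
\]
This defines $\alpha$, which tends to zero with $a$. As the $p_i$ are affinely independent, the $\nu_i$ form a basis of $\R^m$. Put
\begin{align}\label{E501}
\nu=\sum_i\nu_i,\qquad X=\frac q{2\tau_0},\qquad\text{so that}\quad\la\nu_i,X\ra=2\ \text{ for all }i .
\end{align}

We now choose the base points. If $x$ is near $q$ and $T(x)\ge\tau_0$, then $\la\nu_i,x-q\ra\ge-C|x-q|^2$ for all $i$. Thus there is a small closed Euclidean ball $V\subset\Int P$ about $q$ such that $q$ is the unique minimum point of $\la\nu,\cdot\ra$ on $V\cap\{T\ge\tau_0\}$. Let $t_\ep=\ep\tau_0$, and let $x_\ep$ minimize $\la\nu,\cdot\ra$ on
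\[
\{x\in V\mid d_{t_\ep}(x)\ge\Lambda_0\rho(x)\}.
\]
There are points arbitrarily close to $q$ with $T>\tau_0$. So Proposition~\ref{P402} shows that this set is nonempty and that $x_\ep\to q$. By minimality, $d_{t_\ep}(x_\ep)=\Lambda_0\rho(x_\ep)$.

Since $t_\ep/\ep^2\to\infty$, the pointed manifolds $(M,\ep^{-2}g(t_\ep),x_\ep)$ subconverge smoothly and equivariantly to a complete manifold $(M_\infty,g_\infty)$ with $\Rm\ge0$. We use the rescaled coordinate $w=(x-x_\ep)/\ep$. By \eqref{E201}, the gradient of $f_{t_\ep}$ for the rescaled metric is the vector field $(x_\ep+\ep w)/(2\tau_0)$, which tends to $X$. The Hessian of $f_{t_\ep}$ differs from $\Rc$ by $\ep/(2\tau_0)$ times the rescaled metric. After subtracting constants, the potentials therefore converge to a function $f$ with $\Rc=\Hess f$.

The coordinate maps are $1$-Lipschitz, so they subconverge to a $1$-Lipschitz map $\Psi:\R^m\to B_\infty$. Set $\varphi=d\circ\Psi$. By Proposition~\ref{P301}(ii), \eqref{E304} and the convexity of the superlevel sets of $d$, the map $\Psi$ is a homeomorphism from $\{\varphi>\Lambda_0\}$ onto $\{d>\Lambda_0\}$. We identify these two sets. For curves in $\{\varphi\ge r\}$, where $r>\Lambda_0$,
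\begin{align}\label{E502}
\text{length}_{g_\infty}\le\text{length}_{\R^m}\le(1+C/r)\,\text{length}_{g_\infty}.
\end{align}
On the same set, with the Euclidean differential understood almost everywhere,
\begin{align}\label{E503}
|d(f\circ\Psi)-\la X,\cdot\ra|+\big||\na f|-|X|\big|\le C/r,\qquad R\le C/r^2 .
\end{align}
The choice of $x_\ep$ gives
\begin{align}\label{E504}
\{\varphi>\Lambda_0\}\subset\{\la\nu,w\ra\ge0\}.
\end{align}
By \eqref{E201}, $d_{\lambda^2t}(\lambda x)=\lambda d_t(x)$. It follows that $\ep^{-1}d_{t_\ep-\ep^2}(x_\ep+\ep w)\to\varphi(w+X)$. Integrating \eqref{E203} over $[t_\ep-\ep^2,t_\ep]$ and using Proposition~\ref{P401}(ii), we obtain
\begin{align}\label{E505}
|\varphi(w+X)-\varphi(w)-2|\le\eta\qquad\text{whenever }\varphi(w)>\Lambda(\eta).
\end{align}

\textbf{Claim 1:} For each unit vector $e\in\Int Q$, we have $\liminf_{r\to\infty}\varphi(re)/r>0$.

\emph{Proof of Claim 1}: Fix $y=q+s_0e$, with $s_0>0$ much smaller than the radius of $V$ and $T(y)>\tau_0$. In the rescaled metric, let $\gamma_\ep:[0,L_\ep]\to B$ be a shortest geodesic from $x_\ep$ to $y$. Then $L_\ep\le(s_0+o(1))/\ep$. By Proposition~\ref{P402}(i), $d(y)$ is at least a fixed multiple of $1/\ep$. So $L_\ep\to\infty$, and by concavity
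\[
d(\gamma_\ep(s))\ge d(\gamma_\ep(0))+\kappa s
\]
for some $\kappa>0$ independent of $\ep$. By \eqref{E304}, the geodesic stays over $V$ and in the region where Proposition~\ref{P301}(ii) applies. In the rest of this argument, constants may depend on $\kappa$.

Fix a large $r$. Choose $r=r_0<r_1<\dots<r_K=L_\ep$ with $r_1=2r$ and $2\le r_{k+1}/r_k\le4$. In the coordinate $w$, let $v_k=\gamma_\ep(r_{k+1})-\gamma_\ep(r_k)$. The metric comparison and the minimality of $\gamma_\ep$ give
\[
1\le\frac{|v_k|}{r_{k+1}-r_k}\le1+\frac C{r_k},\qquad|v_k+v_{k+1}|\ge r_{k+2}-r_k .
\]
So the angle between $v_k$ and $v_{k+1}$ is at most $Cr_k^{-1/2}$. These angles sum to at most $Cr^{-1/2}$. The direction of $\sum_kv_k$ tends to $e$ as $\ep\to0$. Hence a limit curve $\gamma$ satisfies $\gamma(2r)-\gamma(r)=re+O(\sqrt r)$ for all large $r$. Summing over dyadic scales gives $\gamma(r)=re+O(\sqrt r)$. Thus $\varphi(re)\ge\kappa r-C\sqrt r$, which proves Claim 1.

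For any sequence $r_k\to\infty$, the functions $\varphi(r_k\,\cdot)/r_k$ subconverge to a $1$-Lipschitz function $\Phi\ge0$. Let $U=\{\Phi>0\}$.

\textbf{Claim 2:} For every such limit, $U=\Int Q$.

\emph{Proof of Claim 2}: Let $w_1,w_2\in U$. By concavity, $d$ is at least a fixed multiple of $r_k$ on a shortest geodesic from $r_kw_1$ to $r_kw_2$. This geodesic has length at most $r_k|w_1-w_2|$. By \eqref{E502}, it converges after scaling to the straight segment. So $U$ is convex and $\Phi$ is concave on $U$. By Claim 1, $U\supset\Int Q$.

Let $\Phi$ be differentiable at $w\in U$, with gradient $\mu$. Following shortest geodesics toward the axis and using \eqref{E502}, we find $|\mu|=1$. By \eqref{E505}, $\la\mu,X\ra=2$. For $e\in\Int Q$ and all $s>0$, concavity gives
\[
0<\Phi(se)\le\Phi(w)+\la\mu,se-w\ra ,
\]
so $\la\mu,e\ra\ge0$. Hence $\mu=\sum_ia_i\nu_i$ with $a_i\ge0$, and $\sum_ia_i=1$ by \eqref{E501}. A convex combination of distinct unit vectors has unit length only if it is one of them. So $\mu\in\{\nu_1,\dots,\nu_m\}$.

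It follows that $\Phi=\min_{i\in I}(\la\nu_i,\cdot\ra+c_i)$ on $U$, for some index set $I$ and constants $c_i$. Since $\Phi$ vanishes on $\partial U$,
\[
U=\{w\mid\la\nu_i,w\ra+c_i>0\text{ for all }i\in I\}.
\]
By \eqref{E504}, $\sum_{i=1}^m\la\nu_i,\cdot\ra\ge0$ on $U$. As the $\nu_i$ form a basis, this forces $I=\{1,\dots,m\}$ and $\sum_ic_i\le0$. On the other hand, $U\supset\Int Q$ gives $c_i\ge0$. So all $c_i$ vanish, and Claim 2 is proved.

Note that $X\in\Int Q$. Evaluating \eqref{E503} along the ray through $X$ gives
\[
R+|\na f|^2=|X|^2 .
\]
In particular, $M_\infty$ has bounded curvature.

\textbf{Claim 3:} $(M_\infty,g_\infty)$ has positive curvature operator.

\emph{Proof of Claim 3}: By \eqref{E303}, $\Sigma_\infty$ has Euclidean volume growth. So its soul is a point, and it is contractible. Its retract $B_\infty$ is then simply connected. The complement of the axis is $\Int B_\infty\times S^1$, and the circle is contractible in $M_\infty$. Hence $M_\infty$ is simply connected.

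At a point of the axis, $SO(2)$ rotates one $2$-plane and preserves each de Rham factor. So this plane is tangent to a single factor. Write $M_\infty=M_1\times M_2$, where $M_1$ is that factor if it is not the Euclidean one, and is the plane itself otherwise. Then $O(2)$ acts trivially on $M_2$. Thus $M_2$ is a factor of $\Sigma_\infty$ and has Euclidean volume growth. It is also a steady soliton, so $M_2=\R^k$ by (F4).

If $k\ge1$, then through each point $rX$, with $r$ large, there passes a line of $B_\infty$ on which $d$ is constant. By Claim 1 and \eqref{E502}, these lines subconverge after scaling by $1/r$ to a straight line in $U$. But $Q$ contains no line. Hence $k=0$, and $M_\infty$ is irreducible.

A complete noncompact Einstein manifold with $\Rm\ge0$ is flat, so $M_\infty$ is not Einstein. By Berger's theorem, its holonomy is $SO(n)$ or $U(n/2)$. In the second case, a reflection in $O(2)$ would be holomorphic or antiholomorphic. Its $(-1)$-eigenspace at a fixed point would then have even dimension or dimension $n/2$. That eigenspace is one-dimensional and $n\ge4$, so the holonomy is $SO(n)$.

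By the strong maximum principle \cite{Ham86}, applied to the flow generated by the soliton, the image of $\Rm$ is parallel. It therefore equals the holonomy algebra $\mathfrak{so}(n)$. This proves Claim 3.

In particular, $M_\infty$ is diffeomorphic to $\R^n$ by the soul theorem \cite{CG72}.

\textbf{Claim 4:} $\displaystyle\liminf_{y\to\infty}\frac{f(y)}{\dist(o,y)}=\min_{e\in Q,\ |e|=1}\la X,e\ra$.

\emph{Proof of Claim 4}: We may work in $B_\infty$ and assume that $d(o)>\Lambda_0$. Consider first a sequence $w_k\to\infty$ with $d(w_k)\ge\kappa\dist(o,w_k)$ for some $\kappa>0$. By concavity, $d$ grows linearly along a shortest geodesic from $o$ to $w_k$. Integrating \eqref{E502} and \eqref{E503} along it gives
\[
\dist(o,w_k)=(1+o(1))|w_k|,\qquad f(w_k)=\la X,w_k\ra+o(|w_k|).
\]
By Claim 2, all limit points of $w_k/|w_k|$ lie in $Q$. By Claim 1, every direction in $\Int Q$ arises in this way. This proves the inequality ``$\le$'', and it proves ``$\ge$'' along such sequences.

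Now let $y_k\to\infty$ be arbitrary, and set $r_k=\dist(o,y_k)$. For small $\sigma>0$, move $y_k$ by the fraction $\sigma$ of a shortest geodesic toward $r_kX$. By concavity and Claim 1, the new sequence is of the kind just considered. Both $f$ and $\dist(o,\cdot)$ have changed by at most $C\sigma r_k$. Letting $\sigma\to0$ proves Claim 4.

Finally, the metric $|X|^2g_\infty$ satisfies \eqref{E102}. Since $X/|X|=q$, Claim 4 becomes \eqref{E103}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T101}]
Choose $\alpha$ as in Theorem~\ref{T102} with $\cos\alpha>c$. There is $b\in[0,1)$ with
\[
\frac b{\sqrt{b^2+\tan^2\alpha}}=c .
\]
Fix a unit vector $v\in\R^{m-1}$. Let $p_1,\dots,p_{m-1}$ be the vertices of a regular simplex inscribed in the sphere $\{|p|=1,\ \la p,v\ra=b\}$, and let $p_m=v$. This is possible because $m\ge3$. The $p_i$ are affinely independent, and the mean of the first $m-1$ of them is $bv$.

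If $e=(x',z)\in Q$ is a unit vector, then averaging the first $m-1$ inequalities defining $Q$ gives $b\la v,x'\ra\ge-z\tan\alpha$. This implies $z\ge-c$. Equality holds for $e=(\sqrt{1-c^2}\,v,-c)$, which belongs to $Q$. So the soliton given by Theorem~\ref{T102} satisfies
\begin{align}\label{E506}
\liminf_{y\to\infty}\frac{f(y)}{\dist(o,y)}=-c\le0 .
\end{align}

Since $\Hess f>0$, a critical point of $f$ would force $f\ge C^{-1}\dist(o,\cdot)-C$. This contradicts \eqref{E506}, so $\na f$ vanishes nowhere. Then $\na R=-2\Rc(\na f)$ vanishes nowhere either.

It remains to compute $c'=\inf|\na f|$. By convexity, $f(y)\ge f(x)-|\na f|(x)\dist(x,y)$ for all $x,y$. So \eqref{E506} gives $c'\ge c$. Conversely, suppose that $c'>0$, and let $y(s)$ be the unit speed integral curve of $-\na f$ starting at $o$. Then $f(y(s))\le f(o)-c's$ and $\dist(o,y(s))\le s$. Hence $y(s)\to\infty$, and \eqref{E506} gives $c'\le c$. Therefore $c'=c$, and $\sup R=1-c^2$ by \eqref{E102}.
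\end{proof}

\end{document}
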